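\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\title[Classification of ancient solutions]{Classification of ancient solutions for the Patlak-Keller-Segel equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the ancient solutions of finite mass of the parabolic-elliptic Patlak-Keller-Segel equation in the plane, with no assumption on symmetry, moments or free energy. At mass $8\pi$ they are stationary. At mass $8\pi N$, $N\geq2$, they split as $t\to-\infty$ into $N$ bubbles, whose centers follow a system of attracting points and whose scales are a power of $\log|t|$. Conversely, every trajectory of the point system is realized, and the solutions that follow it are parametrized by at most $3N-1$ real numbers. In particular, up to symmetries there is exactly one even ancient solution of mass $16\pi$.
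\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Patlak-Keller-Segel equation in $\RR^2$,
\begin{equation}\label{PKS}
\pd_tu=\Delta u-\nabla\cdot(u\nabla\phi_u),\qquad \nabla\phi_u=-\frac1{2\pi}\frac{x}{|x|^2}\star u,\qquad u\geq0 .
\end{equation}
It models cells that diffuse and are attracted by a chemical which they secrete \cite{P,KS}. Our solutions are classical, continuous in time with values in $L^1$, and bounded on compact time intervals. The Cauchy problem is well posed in this class, and a solution continues as long as it stays bounded. The mass $M=\int u$ is constant in time, and it is unchanged by the scaling $u\mapsto a^2u(ax,a^2t)$. If the first moment is finite, the free energy $\mathcal F(u)=\int u\log u-\frac12\int u\phi_u$ satisfies
\begin{equation}\label{diss}
\frac{d}{dt}\mathcal F(u)=-\int u|\nabla\log u-\nabla\phi_u|^2 .
\end{equation}
The \emph{bubbles}
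$$Q_{\lambda,q}(x)=\frac{8\lambda^2}{(\lambda^2+|x-q|^2)^2},\qquad Q_\lambda=Q_{\lambda,0},\qquad Q=Q_1,$$
are stationary and have mass $8\pi$. They are the only positive integrable solutions of $-\Delta\log u=u$ \cite{ChL}. They are also the only minimizers of $\mathcal F$ among densities of mass $8\pi$ with finite entropy and finite logarithmic moment \cite{CL}.

Forward in time, the mass separates three behaviors.
\begin{itemize}
\item For $M<8\pi$ solutions are global, and localized data spread in a self-similar way \cite{BDP}.
\item For $M=8\pi$ solutions are global \cite{W}, and they aggregate in infinite time if the second moment is finite \cite{BCM}. Ghoul and Masmoudi \cite{GM} found that for well prepared data the profile is $Q$ and the scale is of order $(\log t)^{-1/2}$. Stability without symmetry was proved in \cite{DDDMW}. Buseghin and Collot \cite{BC} showed that the same law holds for all data with finite second moment.
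\item For $M>8\pi$ solutions blow up in finite time \cite{W}. The collapse of one bubble is described in \cite{HV,RS,CGMN1} and classified for radial data in \cite{Mi,BC2}. The collision of two collapsing bubbles was predicted in \cite{SSV} and constructed in \cite{CGMN2}.
\end{itemize}

We study \emph{ancient} solutions, that is, solutions defined on an interval $(-\infty,T)$. If a sequence of solutions of bounded mass becomes unbounded, rescaling it where the density is largest produces an ancient solution of finite mass. A list of the ancient solutions therefore contains every pattern that aggregation can display at its smallest scale.

The closest earlier result is due to Chen, Li and Wang \cite{CLW}, who build on the work of Suzuki \cite{Su}. They proved that an ancient solution has mass $8\pi N$ with $N$ an integer. They also proved that, along subsequences, its blow-downs converge as measures to $8\pi\sum_j\delta_{\sqrt{-t}\,p_j}$, where $p$ is a critical point of
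$$W(p)=\frac14\sum_j|p_j|^2-4\sum_{j<k}\log|p_j-p_k| .$$
They conjectured that nonzero solutions defined for all $t\in\RR$ are bubbles. Their analysis does not say whether $N\ge2$ occurs, whether $p$ depends on the subsequence, what lies inside the Dirac masses, or how many ancient solutions there are. We answer these questions.

The centers of the bubbles will follow the point system
\begin{equation}\label{points}
\dot q_j=-4\sum_{k\neq j}\frac{q_j-q_k}{|q_j-q_k|^2},\qquad j=1,\dots,N .
\end{equation}
In the variables $p=q/\sqrt{-t}$, $\tau=-\log(-t)$ it reads $\dot p=\nabla W(p)$. The function $W$ is analytic and has compact sublevel sets. Hence every solution $\bar q$ of \eqref{points} extends to $t=-\infty$, and $\bar q(t)/\sqrt{-t}$ tends to a critical point $p^*$ (Lemma \ref{lem:ode}). Let $\cA(\bar q)$ be the set of ancient solutions of mass $8\pi N$ such that, for some $a>0$ and all $j$,
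$$\int_{|x-\bar q_j(t)|<|t|^{1/2-a}}u(x,t)\,dx\longrightarrow8\pi\qquad\text{as }t\to-\infty .$$
In Section \ref{sec:lin} a linear elliptic problem attaches to $p^*$ an $N\times N$ matrix with positive off-diagonal entries. We call $\beta=\beta(p^*)$ its Perron eigenvalue and $\omega=\omega(p^*)$ a positive eigenvector.

\begin{theorem}\label{th:main}
Let $u\not\equiv0$ be an ancient solution of \eqref{PKS}, and let $8\pi N$ be its mass.
\begin{itemize}
\item Rigidity at the critical mass: if $N=1$, then $u=Q_{\lambda,q}$ for some constant $\lambda$ and $q$.
\item Universality of the profile and of the scales: if $N\ge2$, then $u\in\cA(\bar q)$ for some solution $\bar q$ of \eqref{points}. Moreover there are $a,c>0$ and $q_j(t)=\bar q_j(t)+O(|t|^{1/2-a})$ such that
$$u(t)=\sum_{j=1}^NQ_{\lambda_j(t),q_j(t)}+\tilde\eps(t),\qquad \lambda_j(t)^2=c\,\omega_j\,(\log|t|)^{\beta-1},$$
with $\|\tilde\eps(t)\|_{L^1}+\lambda_1(t)^2\|\tilde\eps(t)\|_{L^\infty}\to0$ as $t\to-\infty$.
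\end{itemize}
\end{theorem}

The second theorem lists the elements of each class.

\begin{theorem}\label{th:class}
Let $N\geq2$, let $\bar q$ be any solution of \eqref{points}, and let $k$ be the number of positive eigenvalues of $\nabla^2W(p^*)$. Then $\cA(\bar q)$ is the increasing union, as $\tau\to-\infty$, of the sets $\cA_\tau$ defined in Section \ref{sec:trap}. Let $\cP_\tau(u)\in\RR^{k+N}$ consist of the $k$ unstable coordinates of the centers and the $N$ corrected local second moments \eqref{defJ} of $u$ at time $-e^{-\tau}$. For all sufficiently negative $\tau$, with the explicit convex body $\cD_\tau\subset\RR^{k+N}$ of \eqref{defD}, the following holds.
\begin{itemize}
\item Existence: every point of $\cD_\tau$ equals $\cP_\tau(u)$ for some $u\in\cA_\tau$.
\item Uniqueness: this $u$ is unique, and $\cP_\tau:\cA_\tau\to\cD_\tau$ is a homeomorphism for the topology of $C_{loc}((-\infty,-e^{-\tau}];L^1)$.
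\end{itemize}
\end{theorem}

\begin{remark}
The critical point $p^*$ may be degenerate. Since $\log|p_j-p_k|$ is pluriharmonic, the spectrum of $\nabla^2W(p^*)$ is symmetric about $\frac12$. Translations, rotations and dilations give the eigenvalues $\frac12,\frac12,0,1$. Thus $2N+1\le k+N\le 3N-1$.
\end{remark}

\begin{remark}
Solutions with $N\geq2$ blow up in finite time by \cite{W}, so Theorem \ref{th:main} contains the conjecture of \cite{CLW}. We do not compute $\beta(p^*)$ for $N\ge 2$. In particular we do not determine the sign of $\beta-1$.
\end{remark}

\begin{remark}
For gradient flows that converge backward in time to a smooth critical point, ancient solutions are counted by the unstable modes \cite{CM}. When the backward limit is singular, uniqueness is more delicate; see \cite{ADS} for mean curvature flow. Asymptotics and constructions of flows with several bubbles are given in \cite{CKM} for the ancient Yamabe flow and in \cite{KM} for the critical heat equation.
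\end{remark}

For two bubbles the result takes a simple form.

\begin{corollary}\label{cor:two}
Up to scaling, rotation and time translation, there is exactly one ancient solution of mass $16\pi$ with $u(-x,t)=u(x,t)$. Without this parity condition there are uncountably many, even up to scaling, rotation and translations in space and time.
\end{corollary}

\subsection{Strategy of the proof}
In \cite{GM} the solution is compared with an approximate profile, the error is controlled by an energy estimate, and the scale is read off from the second moment. We keep the last idea. The first two are hard to use here. Nothing is known in advance about the scales, and the bubbles of two solutions may be much farther apart than their width. We therefore put the approximation in the test functions.

A test function of the form $c|z|^2+O(|z|^4)$ sees a concentrated mass $8\pi$ through a linear operator and a quadratic form. For $|z|^4$ this form defines a number $\mu$, which equals $\lambda^2$ on $Q_\lambda$. A Gaussian test function, related to the one in Wei's monotonicity formula \cite{W}, gives a transport equation for the truncated second moment. Concavity in the truncation parameter then forces the profile to be $Q$.

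The same transport equation gives a Volterra equation for $\mu$ with kernel $1/s$. An equation of this kind governs the scale in \cite{DDDMW}. We invert it in $L^\infty$ using the sign of its resolvent, which goes back to Kaluza \cite{Ka}. Finally, solutions of the adjoint problem between the bubbles give a cooperative linear system for the local second moments.

All these identities are multilinear, so they apply to the difference of two solutions, each taken in its own moving frame. This gives uniqueness. Existence follows from topological shooting and compactness, as in the construction of multi-solitons \cite{CMM}.

Sections \ref{sec:mod} to \ref{sec:diff} prove Theorem \ref{th:main}, Sections \ref{sec:uniq} and \ref{sec:ex} prove Theorem \ref{th:class}, and Section \ref{sec:cor} proves the corollary. Three auxiliary lemmas are in the Appendix.

\subsection{Notations and Conventions}
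\begin{itemize}
\item Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ depend on the mass, on a fixed compact set of configurations, and on the constants in the hypotheses. The terms $o(\cdot)$ are uniform in the same sense.
\item $\psi=O_2(|z|^a)$ means $|\nabla^i\psi|\lesssim|z|^{a-i}$ for $i=0,1,2$.
\item For a density $w$ we set $\delta(w)=\int w-8\pi$, $M_1(w)=\int|z|w$ and $I(w)=\int|z|^2w$.
\item $\langle y\rangle=\sqrt{1+|y|^2}$, and a dot denotes a time derivative.
\end{itemize}

\section{Modulation}\label{sec:mod}

\subsection{The backward limit}
We use the symmetrization of Senba and Suzuki \cite{SS},
\begin{equation}\label{sym}
\int u\nabla\phi_u\cdot\nabla\psi=-\frac1{4\pi}\iint K_\psi(x,y)u(x)u(y),\qquad K_\psi=\frac{(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)}{|x-y|^2}.
\end{equation}
It gives $|\frac d{dt}\int\psi u|\lesssim\|\nabla^2\psi\|_\infty$ for solutions of \eqref{PKS}. The next two lemmas are essentially contained in \cite{CLW}. We include short proofs.

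\begin{lemma}\label{lem:atoms}
Let $u_n\ge0$ have bounded mass and solve $\pd_tu_n=\Delta u_n-\nabla\cdot(u_n(\nabla\phi_{u_n}+b_n))$ in $B_{R_n}\times(t_-,t_+]$. Assume that $R_n\to\infty$ and that $b_n\to0$ locally uniformly with all space derivatives. Along a subsequence, $u_n(t)$ converges vaguely to a measure $\rho_t$ for every $t$. Each atom of $\rho_t$ has mass at least $8\pi$, with equality if $t<t_+$. If $x$ is not an atom of $\rho_t$, then $u_n$ and its space derivatives are bounded near $(x,t)$.
\end{lemma}

\begin{proof}
The convergence follows from \eqref{sym}, and the last assertion from \eqref{sym} and Lemma \ref{lem:reg}. Let $\rho_{t_0}(\{0\})=m>0$. Take $\psi=r^2\psi_1(x/r)$, where $\psi_1\geq0$ is supported in $B_2$ and equals $|x|^2$ in $B_1$. Fix a small $h>0$. For $|t-t_0|\le hr^2$, the masses of $u_n(t)$ in $B_r$ and in $B_{r/h}$ both equal $m+O(h)+o(1)$, as $n\to\infty$ and then $r\to0$. Also $K_\psi=O(h)$ if one variable lies outside $B_{r/h}$. Hence
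$$0\le r^{-2}\int\psi\,u_n(t_0\pm hr^2)=\pm h\Big(4m-\frac{m^2}{2\pi}\Big)+O(h^2)+o(1).$$
The lower sign gives $m\geq8\pi$. The upper sign, available if $t_0<t_+$, gives $m\le8\pi$.
\end{proof}

Set $y=x/\sqrt{-t}$, $\tau=-\log(-t)$ and $v(y,\tau)=-t\,u(x,t)$. Then
\begin{equation}\label{eqv}
\pd_\tau v=\Delta v-\nabla\cdot\big(v(\nabla\phi_v+y/2)\big).
\end{equation}

\begin{lemma}\label{lem:down}
If $u\not\equiv0$ is ancient, then $M=8\pi N$, the family $v(\tau)$ is tight as $\tau\to-\infty$, and its limit points have the form $8\pi\sum_j\delta_{p_j}$. Here $p$ ranges over a compact set of configurations of $N$ distinct points.
\end{lemma}

\begin{proof}
The statement is invariant under time translation, so assume $T>0$. Let $\rho_t$, $t\le0$, be a limit of $R^2u(Rx,R^2t)$ as $R\to\infty$. Then $\rho_0=M\delta_0$. By \eqref{sym} no mass is lost, and $\rho_t(|x|>r)\lesssim|t|/r^2$. Away from the atoms, $\rho$ is a nonnegative solution of a linear parabolic equation. On $[t,0]$ the atoms stay in a ball, and outside this ball $\rho$ vanishes at time $0$. By the strong maximum principle it vanishes there at time $t$, and then on the whole complement of the atoms of $\rho_t$, which is connected. So for $t<0$, $\rho_t$ consists of distinct atoms of mass $8\pi$. The set of limit points is compact, so the atoms are uniformly separated.
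\end{proof}

\subsection{Setting up the equations}
For a configuration $p$ let $d(y)=\min_j|y-p_j|$ and
$$\cL_p=\Delta+\Big(\frac y2-4\sum_k\frac{y-p_k}{|y-p_k|^2}\Big)\cdot\nabla,\qquad \cL_0=\Delta-\frac{4z}{|z|^2}\cdot\nabla .$$
In the variable $z=y-p_j$ we have
$$\cL_p=\cL_0+\big(\nabla_jW(p)+G_j(z;p)\big)\cdot\nabla,\qquad G_j=\frac z2+S_j(p)z+O(|z|^2),$$
where $G_j$ is smooth near $0$ and $S_j$ is symmetric and trace free. We restrict $p$ to a neighborhood of a fixed compact set. We choose $C_0$ and $r_0$ so that, for such $p$,
$$|p_j-p_k|\geq10r_0,\qquad |G_j|\le C_0|z|\ \text{ for }|z|\le4r_0,\qquad 9(2C_0+1)r_0^2\le1 .$$
Let $0\le\chi\le1$ be smooth and radial, equal to $1$ in $B_{r_0}$ and supported in $B_{2r_0}$. Suppose that $v$ has mass $8\pi N$ and is weakly close to a sum of Dirac masses as above. The implicit function theorem gives unique nearby centers $p(\tau)$, of class $C^1$, such that
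\begin{equation}\label{center}
\int z\,v_j=0,\qquad v_j(z)=\chi(z)v(p_j+z).
\end{equation}
Put $v_0=v-\sum_jv_j(\cdot-p_j)$, $\delta_j=\delta(v_j)$, $I_j=I(v_j)$ and
$$E=\sum_j(I_j+|\delta_j|).$$
Note that $\int v_0=-\sum\delta_j$. For an ancient solution, $E\to0$ as $\tau\to-\infty$. The function $w=v_j$ solves
\begin{equation}\label{local}
\pd_\tau w=\Delta w-\nabla\cdot\big(w(\nabla\phi_w+b)\big)+g,\qquad\int zw=0,
\end{equation}
where $g$ is supported in $\{r_0\le|z|\le2r_0\}$. Indeed, with $v$ and $\nabla\phi_v$ evaluated at $p_j+z$,
\begin{equation}\label{bg}
b_j=\nabla\phi_v-\nabla\phi_{v_j}+\frac{p_j+z}2-\dot p_j,\qquad g_j=-2\nabla\chi\cdot\nabla v-v\Delta\chi+v(\nabla\phi_{v_j}+b_j)\cdot\nabla\chi .
\end{equation}

We work on an interval $[\tau_1,\tau_0]$ on which $E$ is small. Either $\tau_1=-\infty$, or $\tau_1$ is finite and
\begin{equation}\label{datum}
v(\tau_1)=\sum_j\big[\chi Q_{\ell_j}+c_j\chi(1-\chi)\big](\cdot-p_j),
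\end{equation}
where $c_j=O(\ell_j^2)$ gives each term the mass $8\pi$. In the second case $v_j(\tau_1)$ is radial and equals $Q_{\ell_j}$ in $B_{r_0}$. We then set $v_j(\tau)=v_j(\tau_1)$ for $\tau<\tau_1$. This extension solves \eqref{local} with $b=0$ and $g=O(\ell_j^2)$. Hence estimates for \eqref{local} that use the past are available from time $\tau_1$ on.

\begin{lemma}\label{lem:mod}
We have $|\dot E|\lesssim E$, and more precisely
\begin{equation}\label{rough}
|\dot\delta_j|\lesssim\int_{d\geq r_0}v,\qquad \dot I_j=-4\delta_j+O\Big(\sum_kI_k+\int v_0+E^2\Big).
\end{equation}
Moreover $\dot p=\nabla W(p)+O(E)$. With all space derivatives, $v=O(E)$ in $\{d\geq r_0/16\}$, $b_j=G_j+O(E)$ and $g_j=O(E)$.
\end{lemma}

\begin{proof}
By \eqref{sym} and Lemma \ref{lem:reg} applied to $u$, the function $v$ and its derivatives are bounded in $\{d\geq r_0/32\}$. So $b_j+\dot p_j$ is bounded in $C^1$. Differentiating \eqref{center} gives
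\begin{equation}\label{eqp}
\int b_jv_j+\int zg_j=0 .
\end{equation}
This is a linear equation for $\dot p_j$ with matrix $8\pi\,\mathrm{Id}+O(E)$, so $\dot p$ is bounded. After an integration by parts, $\int\psi g_j=O(\int_{r_0\le d\le2r_0}v)$ for smooth $\psi$. Test \eqref{local} with $1$ and $|z|^2$. The term $b_j(0)$ drops out by \eqref{center}, and we get \eqref{rough} and $|\dot E|\lesssim E$. Lemma \ref{lem:reg} now gives the bound on $v$. Therefore, with all derivatives,
\begin{equation}\label{fields}
\nabla\phi_{v_0}=O(E),\qquad \nabla\phi_{v_k}(z)=-\frac{4z}{|z|^2}+O(E)\quad\text{for }|z|\geq r_0,
\end{equation}
where the second bound uses Taylor's formula and \eqref{center}. Inserting this in \eqref{bg} and \eqref{eqp} gives the rest.
\end{proof}

\subsection{Virial identities}
For $\psi=c|z|^2+O_2(|z|^4)$ define
$$\tilde K_\psi(x,y)=K_\psi(x,y)-K_\psi(x,0)-K_\psi(0,y)+2c,\qquad \cB_\psi(w)=-\frac1{4\pi}\iint\tilde K_\psi(x,y)w(x)w(y).$$
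The term $c|z|^2$ does not contribute to $\tilde K_\psi$. Let $\hat z=\min(|z|,\rho)$ with $0<\rho\le\infty$, and let $a\geq2$. Then
\begin{equation}\label{kernel}
|\nabla^i(\psi-c|z|^2)|\le|z|^{2-i}\hat z^a\ \ (i=1,2)\quad\Longrightarrow\quad|\tilde K_\psi|\lesssim\hat x\hat y(\hat x+\hat y)^{a-2}.
\end{equation}
To see this take $c=0$ and $|y|\le|x|$. If $|y|\geq|x|/2$, each term is $O(\hat x^a)$. Otherwise $|K_\psi(0,y)|\le\hat y^a$ and $|K_\psi(x,y)-K_\psi(x,0)|\lesssim\hat x^a|y|/|x|+\hat y^a$, and we use $\hat x|y|/|x|\le\hat y$.

We measure the square of the scale of $w$ by
\begin{equation}\label{defmu}
\mu(w)=\frac1{64\pi}\cB_{|z|^4}(w),\qquad |\mu(w)|\lesssim M_1(w)^2 .
\end{equation}
The average of $\tilde K_{|z|^4}$ over the angle between $x$ and $y$ is $-4\min(|x|^2,|y|^2)$. This gives $\mu(Q_\lambda)=\lambda^2$.

By \eqref{sym}, a solution of \eqref{local} satisfies
\begin{equation}\label{virial}
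\frac d{d\tau}\int\psi w=\int(\pd_\tau\psi+\cL_0\psi+4c+b\cdot\nabla\psi)w+\cB_\psi(w)-\frac{\delta(w)}{2\pi}\int\Big(\frac{z\cdot\nabla\psi}{|z|^2}-c\Big)w+\int\psi g .
\end{equation}
There is also a global version. Suppose that $\Psi$, $\pd_\tau\Psi$, $\nabla\Psi$, $\nabla^2\Psi$ and $y\cdot\nabla\Psi$ are bounded. Suppose also that $\psi_k=\Psi(p_k+\cdot)-\Psi(p_k)=c_k|z|^2+O_2(|z|^4)$ for each $k$. Then
\begin{equation}\label{virial2}
\frac d{d\tau}\int\Psi v=\int v\,(\pd_\tau+\cL_p)\Psi+\sum_k\big(32\pi c_k+\cB_{\psi_k}(v_k)\big)+O(E^{3/2}).
\end{equation}
Indeed, the self-interaction of $v_k$ equals
$$-4\int\frac{z\cdot\nabla\psi_k}{|z|^2}v_k+\frac{c_k}{2\pi}(64\pi^2-\delta_k^2)+\cB_{\psi_k}(v_k)+O(|\delta_k|I_k),$$
and for the other interactions we use \eqref{fields} and $\int|\nabla\Psi|v\lesssim E^{1/2}$.

Two test functions will be used repeatedly. The first one corrects $|z|^2$ for the strain $S_j$:
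\begin{equation}\label{Xi}
\Xi_j(z;p)=|z|^2+\tfrac12|z|^2\,z\cdot S_j(p)z,\qquad(\cL_0+G_j\cdot\nabla)\Xi_j=\Xi_j-4+O(|z|^3).
\end{equation}
The second one is $\theta(|z|)$, where $\theta(r)=\int_0^rs^3(3r_0-s)_+^3ds\simeq\min(r,1)^4$. By the choice of $r_0$,
\begin{equation}\label{theta}
\cL_0\theta+(2C_0+1)|z||\nabla\theta|\le-2|z|^3(3r_0-|z|)_+^2 .
\end{equation}
Set $\Theta=\theta(d)$ and $m=\int\Theta v$. From \eqref{kernel}, \eqref{virial2} and \eqref{theta},
\begin{equation}\label{eqm}
\dot m\le-c\int_{d\le2r_0}d^3v+C\Big(\sum_jM_1(v_j)^2+E^{3/2}\Big).
\end{equation}
For $r\le1$ and $T-1\le\tau\le T$, put $\rho^2=r^2+T-\tau$ and $\theta_r=\theta(|z|/\rho)$. Then \eqref{theta} gives
\begin{equation}\label{thetar}
(\pd_\tau+\cL_0)\theta_r+C_0|z||\nabla\theta_r|\le0,\qquad\theta_r=\rho^{-4}O_2(|z|^4),\qquad|\nabla\theta_r|\lesssim\rho^{-2}|z| .
\end{equation}

\section{Extraction of the profile}\label{sec:prof}

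Let $w\geq0$ be a solution of \eqref{local} supported in $\overline{B}_{2r_0}$, with $b$ bounded together with its space derivatives. We call $w$ an \emph{$\eps$-solution} if
$$|\delta(w)|+I(w)+\|g\|_\infty+\|w\|_{L^\infty(|z|\geq r_0/2)}\le\eps,\qquad|b|\le C_0|z|+\eps .$$
By Lemma \ref{lem:mod}, $v_j$ is a $CE(T)$-solution on $[T-1,T]$. Define
$$\psi_s(z)=4s\big(1-e^{-|z|^2/4s}\big)=|z|^2-\frac{|z|^4}{8s}+\dots,\qquad V(s,\tau)=\int\psi_s\,w(\tau).$$
The function $\psi_s\simeq\min(|z|^2,s)$ is increasing and concave in $s$, and $\cL_0\psi_s+4=\pd_s\psi_s$. By \eqref{kernel} and the Cauchy-Schwarz inequality, $|\cB_{\psi_s}(w)|\lesssim V/s$. So \eqref{virial} gives
\begin{equation}\label{transport}
(\pd_\tau-\pd_s)V=\cB_{\psi_s}(w)+O(\eps),\qquad|\pd_\tau V|\lesssim V/s+\eps .
\end{equation}

\begin{lemma}\label{lem:slow}
There is a small $\eta>0$ such that every $\eps$-solution on $[T-\frac12,T]$ satisfies
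$$\eps/\eta\le V(s,T)/s\le\eta\quad\Longrightarrow\quad V(2s,T)\le2^{1/8}V(s,T).$$
\end{lemma}

\begin{proof}
Suppose this fails along a sequence with $\eta\to0$. Since $V\le\eps$, we have $s\le\eta\to0$. By \eqref{transport} and concavity, the functions $V(s\sigma,T+st)/V(s,T)$ converge along a subsequence, locally uniformly in $\{\sigma>0,\ t\le0\}$. The limit $\mathcal V\geq0$ is concave and nondecreasing in $\sigma$, and $\mathcal V(2,0)\geq2^{1/8}>1=\mathcal V(1,0)$.

The quartic terms cancel in $\sigma\psi_{s\sigma}-\psi_s$. So \eqref{kernel} with $a=4$ and $\rho=\sqrt s$ gives
$$|\sigma\cB_{\psi_{s\sigma}}(w)-\cB_{\psi_s}(w)|\le C_\sigma(V/s)^{3/2}=o(V/s).$$
Hence $(\pd_t-\pd_\sigma)\mathcal V=\alpha(t)/\sigma$, where $\alpha\in L^\infty_{loc}$ is a weak limit of $s\cB_{\psi_s}/V(s,T)$. Test this with a function of $t$ and integrate over $\sigma_0<\sigma<1$. The left side stays bounded as $\sigma_0\to0$, so $\alpha=0$. Thus $\mathcal V$ is a function of $\sigma+t$ which is concave and nonnegative on all of $\RR$. It must be constant, a contradiction.
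\end{proof}

The ratio $V/s$ decreases from $4\int w$ to $0$. We define $\nu(\tau)$ by $V(\nu^2,\tau)=\eta\nu^2$. Iterating the lemma gives, for $r\geq\nu$,
\begin{equation}\label{tail0}
\int_{|z|\geq r}w\lesssim\frac{V(r^2,\tau)}{r^2}\lesssim\Big(\frac\nu r\Big)^{7/4}+\eps,\qquad\text{hence}\quad M_1(w)\lesssim\nu+\eps .
\end{equation}

\begin{proposition}\label{prop:profile}
Consider a sequence of $\eps$-solutions on $[T-1+o(1),T]$, with $\eps\to0$ and $\nu/\eps\to\infty$, where $\nu=\nu(T)$. Then
$$\nu^2w(\nu y,T+\nu^2t)\longrightarrow Q_a(y)\quad\text{in }L^1(\langle y\rangle dy)\cap L^\infty,$$
locally uniformly in $t\le0$. Here $a$ is determined by $\int\psi_1Q_a=\eta$.
\end{proposition}

\begin{proof}
We have $\nu^2\le\eps/\eta\to0$. For bounded $t$, \eqref{transport} and \eqref{tail0} show that $\nu(T+\nu^2t)\simeq\nu$. By \eqref{tail0}, the first moment of the rescaled density outside $B_R$ is $O(R^{-3/4}+\eps/\nu)$. So any limit $U(t)$ has mass $8\pi$ and center of mass $0$, and $\int\psi_1U(t)>0$. By Lemma \ref{lem:atoms} it has no atom. With Lemma \ref{lem:reg} we get convergence in the stated norms along a subsequence, and $U$ is an ancient solution of \eqref{PKS}.

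Let $\mathcal K$ be the set of all $U(0)$ obtained from all such sequences. By a diagonal argument $\mathcal K$ is compact in $L^1(\langle y\rangle dy)\cap L^\infty$, so $\mathcal F$ attains its maximum on $\mathcal K$ at some $U(0)$. Each $U(t)$, $t<0$, is a rescaling of an element of $\mathcal K$, and $\mathcal F$ is scale invariant at mass $8\pi$. Hence $\mathcal F(U(t))\le\mathcal F(U(0))$. By \eqref{diss} the dissipation vanishes, so $-\Delta\log U=U$ and $U$ is a bubble \cite{ChL}. The maximum of $\mathcal F$ on $\mathcal K$ is therefore its absolute minimum at mass $8\pi$. By \cite{CL} every element of $\mathcal K$ is a bubble, and the normalization gives $\mathcal K=\{Q_a\}$. Every limit $U$ then has constant free energy, so it is stationary.
\end{proof}

Since $Q$ has infinite second moment and $I(w)\le\eps$, the proposition excludes $\nu^2\gtrsim\eps$. Thus
\begin{equation}\label{small}
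M_1(w(T))^2=o(\eps)\qquad\text{as }\eps\to0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main} for $N=1$]
For $w=u$, without cutoff, \eqref{transport} holds with $\eps=0$ on an infinite time interval. The proof of Lemma \ref{lem:slow} applies at every scale $s$, since the smallness of $s$ was only used to obtain a long rescaled time interval. So \eqref{tail0} holds with $\eps=0$. The first moment is therefore finite, and we translate the conserved center of mass to $0$. The proof of Proposition \ref{prop:profile} applies in the same way to sequences of such solutions. For the constant sequence it shows that $u$ is a stationary bubble.
\end{proof}

From now on $N\geq2$.

\section{Linear operators and interaction matrix}\label{sec:lin}

We first solve the adjoint problem between the bubbles.

\begin{proposition}\label{prop:adj}
Let $p^*$ be a critical point of $W$. For each $j$ there is a unique bounded continuous function $\Psi_j$ such that
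$$\cL_{p^*}\Psi_j=\Psi_j\quad\text{in }\RR^2\setminus\{p_1^*,\dots,p_N^*\},\qquad\Psi_j(p^*_k)=-4\cdot\mathbf 1_{j=k}.$$
The functions $\nabla\Psi_j$, $\nabla^2\Psi_j$ and $y\cdot\nabla\Psi_j$ are bounded. There is a matrix $A$ such that
\begin{equation}\label{expPsi}
\Psi_j(p_k^*+z)=\mathbf 1_{j=k}\big(\Xi_j(z;p^*)-4\big)-\tfrac18A_{jk}|z|^4+O_2(|z|^{21/5}),
\end{equation}
and $A_{jk}>0$ for $j\neq k$.
\end{proposition}

\begin{proof}
Let $\varrho\geq0$ be smooth, constant near the poles and equal to $|y|$ for large $|y|$. Then $C+\varrho$ is a supersolution of $\cL_{p^*}-1$. This gives the maximum principle for bounded solutions, hence uniqueness.

Let $\Psi^0=[\chi(\Xi_j-4)](\cdot-p_j^*)$. By \eqref{Xi} and \eqref{theta},
$$|(\cL_{p^*}-1)\Psi^0|\lesssim\min(d,1)^3\lesssim-(\cL_{p^*}-1)\Theta .$$
Solving Dirichlet problems on an exhaustion, with barriers $\pm C\Theta$, gives a solution $\Psi_j=\Psi^0+\psi$ with $|\psi|\lesssim\Theta$. The function $-t\Psi_j(x/\sqrt{-t})$ solves a backward parabolic equation whose drift is bounded for large $|x|$. So $\nabla\Psi_j$ and $\nabla^2\Psi_j$ are bounded at infinity, and then the equation bounds $y\cdot\nabla\Psi_j$.

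Near a pole, scaled elliptic estimates give $\psi=O(|z|^4)$ and $\cL_0\psi=O(|z|^3)$, with the corresponding bounds on all derivatives. Write $\psi=r^4f(s,\vartheta)$ in polar coordinates, with $s=\log r$. Then $f$ is bounded and
$$f_{ss}+4f_s+f_{\vartheta\vartheta}=O(e^s)\qquad\text{as }s\to-\infty .$$
The angular mean $\bar f$ is therefore a constant plus $O(e^s)$. The norm $n=\|f-\bar f\|_{L^2(d\vartheta)}$ is bounded and satisfies $n''+4n'-n\geq-Ce^s$. Since $\frac1{25}+\frac45<1$, comparison gives $n\lesssim e^{s/5}$. Elliptic estimates yield \eqref{expPsi}.

By the strong maximum principle, $\Psi_j<0$ away from the poles. Near $p_k^*$ the function $|z|^4+|z|^5$ is a subsolution, because $\cL_0|z|^4=0$ and $\cL_0|z|^5=5|z|^3$. So $-\Psi_j\gtrsim|z|^4$ there, and $A_{jk}>0$ for $k\neq j$.
\end{proof}

By the Perron-Frobenius theorem, $A$ has a simple real eigenvalue $\beta$ which exceeds the real parts of all the others. There are positive vectors with $A\omega=\beta\omega$, $A^T\omega^*=\beta\omega^*$ and $\omega^*\cdot\omega=1$. As a check, for one bubble $\Psi_1=-4e^{-|y|^2/4}$ and $\beta=1$, in agreement with a constant scale.

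We also need a Liouville property for the linearization at $Q$. Let $\mathcal Mf=f/Q-\phi_f$.

\begin{lemma}\label{lem:liouville}
Let $f$ be a smooth solution of $\pd_tf=\nabla\cdot(Q\nabla\mathcal Mf)$ for $t\le0$. Assume that $\int f=0$, $\int yf=0$ and $\int_{|y|\geq R}|f|\lesssim(1+R)^{-2}$ for $R\geq0$, uniformly in $t$. Then $f=c\,\pd_\lambda Q_\lambda|_{\lambda=1}$ with $c$ constant.
\end{lemma}

\begin{proof}
Interior estimates on dyadic annuli give $|\nabla^if|\lesssim\langle y\rangle^{-4-i}$. Hence $\mathcal Mf$ and $\mathcal E=\int f\mathcal Mf$ are bounded, and $\dot{\mathcal E}=-2\int Q|\nabla\mathcal Mf|^2$. Along a sequence $t\to-\infty$ the dissipation tends to $0$ and $\mathcal Mf$ tends locally to a constant. Since $\int f=0$, we get $\mathcal E\to0$, and so $\mathcal E\le0$ for all $t$.

Under stereographic projection, $\mathcal E$ is a positive multiple of $\sum_{l\geq1}(1-\frac2{l(l+1)})\|f_l\|^2$, where the $f_l$ are the spherical harmonics of $f/Q$. So $\mathcal E\equiv0$ and $f$ lies in the span of $\pd_\lambda Q_\lambda$, $\pd_1Q$ and $\pd_2Q$. These are stationary, and $\int yf=0$ removes the last two.
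\end{proof}

\section{Derivation of the law of $\mu$}\label{sec:law}

\subsection{One bubble}
Let $\ell$ be small and $L=\log(1/\ell^2)$. We say that $w$ has \emph{size at most $\ell$} if it is an $\eps$-solution with $\eps\lesssim\ell^{4/3}$ and
$$M_1(w)^2+|\delta(w)|+\int|z|^4w+\|g\|_\infty+\|w\|_{C^1(|z|\geq r_0/2)}\lesssim\ell^2 .$$
We write $\mu(\tau)=\mu(w(\tau))$. We fix $h\simeq1/L$ such that $h/\ell^2$ is an integer.

\begin{proposition}\label{prop:law}
Let $w$ have size at most $\ell$ on $[T-5,T]$. Then, on $[T-4,T]$,
\begin{equation}\label{tail}
\int_{|z|\geq r}w\lesssim\frac{\ell^2}{r^2},\qquad I(w)\lesssim\ell^2L .
\end{equation}
At time $T$, as $\ell\to0$,
\begin{gather}
I(w)=8\pi\int_0^h\frac{\mu(T-\sigma)}{\sigma+\ell^2}d\sigma+O(\ell^2\log L),\label{avg}\\
8\pi\mu=\frac{I(w)}L+o(\ell^2),\qquad M_1(w)^2\lesssim|\mu|+o(\ell^2),\qquad\cB_{\Xi_j}(w)=o(\ell^2).\label{law}
\end{gather}
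\end{proposition}

\begin{proof}
Use $\theta_r$ in \eqref{virial}. By \eqref{kernel} and \eqref{thetar}, $\frac d{d\tau}\int\theta_rw\le C\ell^2\rho^{-4}$. The initial value is $O(\ell^2)$, and integration gives \eqref{tail} at time $T$. The same argument applies at the earlier times.

By \eqref{tail}, the error in \eqref{transport} is in fact $O(\ell^2L)$, and so is $\frac d{d\tau}I(w)$. We have $|\cB_{\psi_\sigma}|\lesssim1$. Also \eqref{kernel} with $a=5/2$ gives
\begin{equation}\label{Bs}
\Big|\cB_{\psi_\sigma}(w)+\frac{8\pi\mu}\sigma\Big|\lesssim\sigma^{-5/4}\int|z|^{3/2}w\int|z|w\lesssim\sigma^{-5/4}\ell^{5/2}.
\end{equation}
Integrate \eqref{transport} along the lines on which $s+\tau$ is constant, and use $V(0,\tau)=0$. For $0\le s\le h$ we obtain
\begin{equation}\label{volterra}
V(s,T-h)=8\pi\int_0^s\frac{\mu(T-h+s-\sigma)}{\sigma+\ell^2}d\sigma+O(\ell^2).
\end{equation}
Moreover $\pd_sV\lesssim\int\min(|z|^4/s^2,1)w\lesssim\min(1,\ell^2/s,\ell^2/s^2)$, and $V(\infty,\tau)=I(w(\tau))$. So, for $s\le h$,
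\begin{equation}\label{Vvar}
\begin{aligned}
|V(s,T-h)-V(h,T-h)|&\lesssim\ell^2\log\frac{h+\ell^2}{s+\ell^2},\\
V(h,T-h)&=I(w(T))+O(\ell^2\log L).
\end{aligned}
\end{equation}
This proves \eqref{avg}.

To prove \eqref{law}, consider any sequence with $\ell\to0$. Since $V(s)\lesssim\sqrt sM_1$, we have $\nu(T)\lesssim\ell$, and we may assume that $\nu(T)/\ell$ converges. If the limit is positive, Proposition \ref{prop:profile} applies. If it is zero, then \eqref{transport} and \eqref{tail0} give $V(\ell^2,T-\sigma\ell^2)=o(\ell^2)$ for bounded $\sigma$, and so $M_1=o(\ell)$ at these times by \eqref{tail}. In both cases the last two assertions of \eqref{law} hold, since $\cB_{\Xi_j}$ vanishes on radial functions. In both cases also
\begin{equation}\label{slow}
\mu(T-\sigma\ell^2)-\mu(T)=o(\ell^2)\quad\text{locally uniformly in }\sigma\geq0 .
\end{equation}
In the time unit $\ell^2$, the estimates \eqref{volterra}, \eqref{Vvar} and \eqref{slow} are the hypotheses of Lemma \ref{lem:renewal} with $n=h/\ell^2$. Since $\log n=L+O(\log L)$, the first assertion of \eqref{law} follows.
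\end{proof}

\subsection{Decay of $E$}

\begin{lemma}\label{lem:decay}
For each ancient solution, $E=O(e^{9\tau/10})$ as $\tau\to-\infty$.
\end{lemma}

\begin{proof}
Let $X=\sum_j\int\Xi_jv_j\simeq\sum_jI_j$ and $E'=X+\int v_0$. For a small fixed $a>0$, Lemma \ref{lem:mod} gives
$$0\le I_j(\tau\pm a)=\mp4a\delta_j(\tau)+O\big(E'+a^2E+E^2\big)(\tau).$$
Hence $E\lesssim E'$. By \eqref{virial}, \eqref{Xi}, \eqref{small} and $\sum\delta_j=-\int v_0$,
$$\dot X\geq X+4\int v_0-C\int_{d\le2r_0}d^3v-o(E).$$
In view of \eqref{eqm} and \eqref{small}, for a large constant $C'$ the function $Y=X-C'm$ satisfies $\dot Y\geq\frac9{10}E'$ near $-\infty$. It tends to $0$ at $-\infty$, so $0\le Y\le E'$ and $\dot Y\geq\frac9{10}Y$. Thus $\int_{-\infty}^\tau E\lesssim Y(\tau)=O(e^{9\tau/10})$. We conclude with $|\dot E|\lesssim E$.
\end{proof}

By Lemmas \ref{lem:mod}, \ref{lem:decay} and \ref{lem:ode}, the centers of an ancient solution converge to a critical point $p^*$. From now on $r_0$ and $\chi$ are those attached to the single configuration $p^*$. All the above applies with this choice. For some $\gamma\in(0,1)$ and all sufficiently negative $\tau$, we have
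\begin{equation}\label{regime}
E\le e^{4\tau/5},\qquad|p-p^*|\le|\tau|^{-\gamma}.
\end{equation}

\subsection{The system for the second moments}
We move $\Psi_j$ to the configuration $p$ by setting
$$\Psi_j(y;p)=\Psi_j\Big(y+\sum_k\chi\Big(\frac{y-p_k}2\Big)(p_k^*-p_k)\Big)+\chi\Big(\frac z2\Big)\big(\Xi_j(z;p)-\Xi_j(z;p^*)\big),\qquad z=y-p_j .$$
The corrected second moments are
\begin{equation}\label{defJ}
J_j(\tau)=e^{-\tau}\Big(32\pi+\int\Psi_j(y;p(\tau))\,v(y,\tau)\,dy\Big).
\end{equation}
The factor $e^{-\tau}$ converts them back to the variable $x$. We also set $\mu_j=\mu(v_j)$ and
\begin{equation}\label{defl}
\ell(\tau)^2=\sup_{\tau_1\le\sigma\le\tau}e^{\frac34(\tau-\sigma)}\Big(\sum_jM_1(v_j)^2+E^{3/2}\Big)(\sigma),\qquad L=\log\frac1{\ell^2}.
\end{equation}
Under \eqref{regime} we have $\ell^2\lesssim e^{3\tau/4}$. Also $\ell(\sigma)^2\le e^{\frac34(\sigma-\tau)}\ell(\tau)^2$ for $\sigma\le\tau$.

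\begin{proposition}\label{prop:ode}
Assume \eqref{regime} on $[\tau_1,\tau_0]$, with $\tau_0$ sufficiently negative. For $\tau$ in this interval, each $v_j$ has size at most $\ell(\tau)$ on $[\tau-5,\tau]$, and $\nabla^iv=O(\ell^2)$ in $(L^1\cap L^\infty)(d\geq r_0/16)$ for each $i$. Moreover
\begin{gather}
e^\tau J_j=I_j+O(\ell^2),\qquad e^\tau|J|\simeq E\simeq\ell^2L,\label{JI}\\
e^\tau\dot J_j=-8\pi\sum_kA_{jk}\mu_k+\cB_{\Xi_j}(v_j)+O(|\tau|^{-\gamma}\ell^2).\label{ode1}
\end{gather}
In particular, as $\tau_0\to-\infty$,
\begin{equation}\label{ode2}
\dot J=-\frac1L\big(AJ+o(|J|)\big).
\end{equation}
\end{proposition}

\begin{proof}
Integrate \eqref{eqm}, and then the first bound of \eqref{rough}, from $\tau_1$. This gives $m+|\delta_j|\lesssim\ell^2$. Lemma \ref{lem:reg} then gives the bounds on $\nabla^iv$ and $g_j$. So $v_j$ has size at most $\ell$, and $E\lesssim\ell^2L$ by \eqref{tail}. Also $e^\tau J_j=I_j-4\delta_j+O(m)=I_j+O(\ell^2)$.

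Near $p_k$ we have $G_k(z;p)-G_k(z;p^*)=(S_k(p)-S_k(p^*))z+O(|p-p^*||z|^2)$. The linear term produces an error of order $|z|^2$ only when $k=j$, and the change of $\Xi_j$ cancels it. Since $|\dot p|\lesssim|\tau|^{-\gamma}$, we get
$$|(\pd_\tau+\cL_p-1)\Psi_j(\cdot\,;p)|\lesssim|\tau|^{-\gamma}\min(d,1)^3+E\min(d,1).$$
By \eqref{tail}, the integral of this against $v$ is $O(|\tau|^{-\gamma}\ell^2)$. By \eqref{kernel} and \eqref{tail}, the remainder in \eqref{expPsi} contributes $O(\ell^{11/5})$ to $\cB$. So \eqref{virial2} and \eqref{defmu} give \eqref{ode1}. In particular $|\dot J|\lesssim e^{-\tau}\ell^2$.

Fix $\tau$, and let $\sigma$ attain the supremum in \eqref{defl} up to a factor $2$. Then $\ell^2\simeq e^{\frac34(\cdot-\sigma)}\ell(\sigma)^2$ on $[\sigma,\tau]$. Since $E^{3/2}=o(\ell^2)$, we have $\sum M_1(v_j)^2\simeq\ell^2$ at time $\sigma$. So \eqref{law} gives $|J(\sigma)|\gtrsim e^{-\sigma}\ell(\sigma)^2L(\sigma)$. On the other hand $|J(\tau)-J(\sigma)|\lesssim e^{-\sigma}\ell(\sigma)^2$. Hence
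$$|J(\tau)|\gtrsim e^{-\sigma}\ell(\sigma)^2L(\sigma)\gtrsim e^{-\tau}\ell(\tau)^2L(\tau).$$
This completes \eqref{JI}. Finally \eqref{ode2} follows from \eqref{ode1} and \eqref{law}.
\end{proof}

\section{Bounds on the difference of two bubbles}\label{sec:diff}

\subsection{The local estimate}
We say that $w$ has \emph{size $\ell$} if it has size at most $\ell$ and $\mu(w)\simeq\ell^2$. If this holds on $[T-5,T]$, then $\nu\simeq\ell$ on $[T-4,T]$. Proposition \ref{prop:profile}, \eqref{tail} and Lemma \ref{lem:reg} then give, on $[T-3,T]$,
\begin{equation}\label{point}
w+(\ell+|z|)|\nabla w|\lesssim\ell^2(\ell+|z|)^{-4}.
\end{equation}
We use the norm $\|f\|=\int(1+|z|/\ell)^{3/2}|f|$.

\begin{proposition}\label{prop:diff}
Let $w$ and $\tilde w$ have size $\ell$ on $[T-5,T]$, and let $f=w-\tilde w$. Assume that on this interval
$$\|f\|\le D,\qquad\Big|\int f\Big|+\int|z|^4|f|+\|g-\tilde g\|_\infty\le\ell^2P,\qquad\|b-\tilde b\|_{C^1(B_{2r_0})}\le P .$$
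Then, on $[T-1,T]$ and for $\ell\le r\le1$,
\begin{equation}\label{dtail}
\int_{|z|\geq r}|f|\lesssim\frac{\ell^2}{r^2}(D+rP).
\end{equation}
At time $T$, as $\ell\to0$,
\begin{align}
\|f\|&\lesssim\ell^{-2}|\mu(w)-\mu(\tilde w)|+o(1)(D+\ell^{1/4}P),\label{dcore}\\
\|f\|&\lesssim\frac{|I(w)-I(\tilde w)|}{\ell^2L}+o(1)(D+P).\label{dlaw}
\end{align}
\end{proposition}

\begin{proof}
\emph{Proof of \eqref{dtail}.} For any $f\in L^1$,
$$\Big|2\pi\nabla\phi_f(z)+\frac z{|z|^2}\int f\Big|\le\frac1{|z|}\int\frac{|y||f(y)|}{|z-y|}dy .$$
We apply this to $w$, using \eqref{point}. We also apply it to $f$, using $\int\frac{|y|\,dz}{(\ell+|z|)|z||z-y|}\lesssim\log(2+|y|/\ell)$. This gives
\begin{equation}\label{pot}
\Big|\nabla\phi_w+\frac{4z}{|z|^2}\Big|\lesssim\frac\ell{|z|^2}\ \text{ in }B_1,\qquad\int_{B_1}\frac{|\nabla\phi_f|}{\ell+|z|}\lesssim\|f\|+L\Big|\int f\Big| .
\end{equation}
Kato's inequality reads
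\begin{equation}\label{kato}
\pd_\tau|f|\le\Delta|f|-\nabla\cdot\big(|f|(\nabla\phi_w+b)\big)+\big|\nabla\cdot\big(\tilde w(\nabla\phi_f+b-\tilde b)\big)\big|+|g-\tilde g| .
\end{equation}
Test it with $\theta_r$. By \eqref{thetar} and \eqref{pot}, $(\pd_\tau+\Delta+(\nabla\phi_w+b)\cdot\nabla)\theta_r\le C\ell|z|\rho^{-4}$, which contributes $C\ell^2\rho^{-4}D$. By \eqref{point} and \eqref{pot}, the term $\nabla\cdot(\tilde w\nabla\phi_f)$ contributes $C\ell^2\rho^{-4}(D+\ell^2LP)$. The terms with $b-\tilde b$ and $g-\tilde g$ contribute $C\ell^2\rho^{-3}P$. The initial value is $O(\ell^2P)$. Integration gives \eqref{dtail} at time $T$, and likewise on $[T-1,T]$.

\emph{Proof of \eqref{dcore}.} Take any sequence with $\ell\to0$, and rescale by $z=\ell y$, $\tau=T+\ell^2t$. Along a subsequence $w$ and $\tilde w$ converge to stationary bubbles $Q_a$ and $Q_{\tilde a}$, with $a,\tilde a\simeq1$. By \eqref{point} the convergence holds in the norm $\|\cdot\|$. If $a\neq\tilde a$, then \eqref{dcore} follows from $\int(1+|y|)^{3/2}|Q_a-Q_{\tilde a}|\lesssim|a^2-\tilde a^2|$.

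If $a=\tilde a$, divide the rescaled $f$ by $D'=D+\ell^{1/4}P$. The rescaled difference of the drifts, divided by $D'$, is $O(\ell^{3/4})$. By \eqref{dtail}, the part of $\|f\|/D'$ coming from $|y|\geq R$ is $O(R^{-1/2}+\ell^{1/4})$. With interior estimates we get convergence in the weighted norm along a subsequence, locally uniformly in $t\le0$. After rescaling by $a$, the limit satisfies the hypotheses of Lemma \ref{lem:liouville}. So it equals $c\,\pd_aQ_a$ with $c$ constant. The quadratic form $\mu$ is continuous for the weighted norm, hence $(\mu(w)-\mu(\tilde w))/(\ell^2D')\to2ac$. This proves \eqref{dcore}.

\emph{Proof of \eqref{dlaw}.} In both cases above, $(\mu(w)-\mu(\tilde w))/(D+P)$ is $O(\ell^2)$ and satisfies \eqref{slow}. Subtract the identities \eqref{virial} for $w$ and $\tilde w$, with $\psi=\psi_\sigma$. The terms containing $\delta$ or $g$ differ by $O(\ell^2(D+P))$. By \eqref{dtail}, $\int b\cdot\nabla\psi_\sigma f=O(\ell^2L(D+P))$. Since $\int z\tilde w=0$, \eqref{point} gives $|\int\nabla\psi_\sigma\tilde w|\lesssim\ell^2\sigma^{-1/2}$, and so
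$$\Big|\int(b-\tilde b)\cdot\nabla\psi_\sigma\,\tilde w\Big|\lesssim\ell^2P(L+\sigma^{-1/2}).$$
Over $0<\sigma<h$ all these errors integrate to $O(\ell^2(D+P))$. By bilinearity, the bounds on $\cB_{\psi_\sigma}$, including \eqref{Bs}, hold for the difference with an extra factor $D$. Thus \eqref{volterra} holds for the difference, with its error multiplied by $D+P$. The same is true of \eqref{Vvar}, by \eqref{dtail} and the same estimates with $\psi=|z|^2$. Lemma \ref{lem:renewal} gives
$$8\pi(\mu(w)-\mu(\tilde w))=\frac{I(w)-I(\tilde w)}L+o(\ell^2)(D+P).$$
Together with \eqref{dcore}, this is \eqref{dlaw}.
\end{proof}

\subsection{The sharp law}
Let $K=|\beta|+1$ and
$$\mathcal C=\{J\in[0,\infty)^N:\ J_j/\omega_j\le2J_k/\omega_k\text{ for all }j,k\}.$$

\begin{lemma}\label{lem:sharp}
Assume \eqref{regime}, $J\in\mathcal C$ and $|\tau|^{-K}\le\omega^*\cdot J\le|\tau|^K$ on $(-\infty,\tau_0]$, with $\tau_0$ sufficiently negative. Then each $v_j$ has size $\ell(\tau)$ on $[\tau-5,\tau]$, and for some $c>0$,
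$$\omega^*\cdot J=c|\tau|^\beta\big(1+O(|\tau|^{-\gamma})\big).$$
\end{lemma}

\begin{proof}
By \eqref{JI} and \eqref{ode2}, $L=|\tau|+O(\log|\tau|)$, and $\ell$ varies by a bounded factor on bounded time intervals. Since $J\in\mathcal C$, \eqref{law} gives $\mu_j\simeq\ell^2$.

Apply \eqref{dcore} to $w=v_j$ and to its rotation $\tilde w$ by $\pi/2$. Here $\mu(w)=\mu(\tilde w)$ and $P\lesssim1$. The quantity $D(\tau)=\sup_{\sigma\le\tau}\|f(\sigma)\|$ is finite and $\ell$ is increasing, so $D\le\frac12(D+\ell^{1/4})$. The rotation changes the sign of $\cB_{\Xi_j}$, so $|\cB_{\Xi_j}(v_j)|\lesssim\ell^2D\lesssim\ell^{9/4}$. With $X=\omega^*\cdot J$, equation \eqref{ode1} becomes
$$\dot X=-8\pi\beta e^{-\tau}\sum_k\omega_k^*\mu_k+O(|\tau|^{-1-\gamma}X).$$
Multiply \eqref{avg} by $e^{-T}$ and integrate over $T\in[\tau-1,\tau]$, with $\ell=\ell(\tau)$ frozen. The shift by $\sigma$ changes the integral of $e^{-T}\mu_k$ by $O(\sigma e^{-\tau}\ell^2)$. Therefore
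$$8\pi\int_{\tau-1}^\tau e^{-T}\sum_k\omega_k^*\mu_k\,dT=\frac{X(\tau)}{|\tau|}\Big(1+O\Big(\frac{\log|\tau|}{|\tau|}\Big)\Big).$$
So $X(\tau-1)/X(\tau)=1+\beta/|\tau|+O(|\tau|^{-1-\gamma})$. Since also $\dot X=O(X/|\tau|)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} for $N\geq2$]
Lemmas \ref{lem:decay} and \ref{lem:ode} give a solution $\bar q=\sqrt{-t}\,\bar p$ of \eqref{points} with $p-\bar p$ exponentially small. So $u\in\cA(\bar q)$, and we take $q_j=\sqrt{-t}\,p_j$.

Proposition \ref{prop:ode} applies. By \eqref{JI} and $I_j\geq0$ we have $\omega^*\cdot J\simeq|J|$. Since $L\gtrsim|\tau|$, \eqref{ode2} gives $\log|J|=O(\log|\tau|)$, and then $L\sim|\tau|$ by \eqref{JI}. In the time $\sigma=\log|\tau|$, with $\hat J=J/(\omega^*\cdot J)$, equation \eqref{ode2} reads
$$\frac d{d\sigma}\log(\omega^*\cdot J)=\beta+o(1),\qquad\frac{d\hat J}{d\sigma}=(A-\beta)\hat J+o(1).$$
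The matrix $A-\beta$ is exponentially stable on the hyperplane orthogonal to $\omega^*$. Hence $\hat J\to\omega$. Lemma \ref{lem:sharp} now applies and gives $J_j\sim c\,\omega_j|\tau|^\beta$. By \eqref{law}, $8\pi e^{-\tau}\mu_j\sim c\,\omega_j|\tau|^{\beta-1}$. Proposition \ref{prop:profile} shows that $v_j-Q_{\sqrt{\mu_j}}$ is $o(1)$ in $L^1$ and $o(\ell^{-2})$ in $L^\infty$, while $v_0=O(\ell^2)$ in both norms. Returning to the variables $(x,t)$ ends the proof.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

\subsection{The trapped regime}\label{sec:trap}
Fix a solution $\bar q=\sqrt{-t}\,\bar p(\tau)$ of \eqref{points}, with $\bar p\to p^*$. Let $H=\nabla^2W(p^*)$, and let $\Pi$ be the orthogonal projection on the sum of its positive eigenspaces. Let $4\kappa\le\frac12$ be the smallest positive eigenvalue. Define
\begin{equation}\label{defD}
\begin{gathered}
\cP_\tau(u)=\big(\Pi(p-\bar p)(\tau),\,J(\tau)\big),\\
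\cD_\tau=\big\{(\zeta,J)\in\operatorname{Ran}\Pi\times\mathcal C:\ |\zeta|\le e^{\kappa\tau},\ |\tau|^{-K}\le\omega^*\cdot J\le|\tau|^K\big\}.
\end{gathered}
\end{equation}
A solution of mass $8\pi N$ is \emph{trapped} at time $\tau$ if it has centers \eqref{center} with
\begin{equation}\label{trap}
E\le e^{4\tau/5},\qquad|(1-\Pi)(p-\bar p)|\le e^{\kappa\tau},\qquad\cP_\tau(u)\in\cD_\tau .
\end{equation}
This implies \eqref{regime}, with $\gamma$ depending only on $\bar q$. Let $\cA_{\tau_0}$ be the set of ancient solutions that are trapped for all $\tau\le\tau_0$. These sets increase as $\tau_0$ decreases, and they are contained in $\cA(\bar q)$.

Conversely, let $u\in\cA(\bar q)$. After relabeling, $p-\bar p$ is exponentially small. By Lemma \ref{lem:ode} and the previous sections,
\begin{equation}\label{strict}
E=O(e^{9\tau/10}),\qquad p-\bar p=O(e^{2\kappa\tau}),\qquad J\sim c|\tau|^\beta\omega .
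\end{equation}
So $u\in\cA_{\tau_0}$ for some $\tau_0$. This proves the first assertion of Theorem \ref{th:class}.

\begin{proposition}\label{prop:uniq}
If $\tau_0$ is sufficiently negative, $\cP_{\tau_0}$ is injective on $\cA_{\tau_0}$.
\end{proposition}

The proof takes the rest of the section. Let $v$ and $\tilde v$ have the same image. By Lemma \ref{lem:sharp}, $|J|\simeq|\tilde J|$ on $(-\infty,\tau_0]$. So all the $v_j$ and $\tilde v_j$ have size $\ell$, where $\ell$ and $d$ refer to $v$. Set
$$F=v-\tilde v,\qquad F_j(z)=v(p_j+z)-\tilde v(\tilde p_j+z),\qquad f_j=\chi F_j=v_j-\tilde v_j,$$
and let $\chi_0=1-\sum_j\chi(\cdot-p_j)$. We will estimate
\begin{gather*}
D=\sum_j\|f_j\|,\qquad Z=|p-\tilde p|,\qquad\Omega=\sum_j\int\theta|f_j|+\int\Theta\chi_0|F|,\\
P=Z+\ell^{-2}\Big(\Omega+\sum_j\Big|\int f_j\Big|\Big).
\end{gather*}
These functions are bounded. We write
$$X^*(\tau)=\sup_{\sigma\le\tau}e^{(\sigma-\tau)/8}X(\sigma),\qquad R=(D+P)^*,\qquad R_0=R(\tau_0),$$
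so that $R(\tau)\le e^{(\tau_0-\tau)/8}R_0$. Our aim is to show that $R_0=o(1)R_0$ as $\tau_0\to-\infty$.

\subsection{Estimation of the coefficients}
The function $F$ solves
\begin{equation}\label{eqF}
\pd_\tau F=\Delta F-\nabla\cdot\big(F(\nabla\phi_v+y/2)\big)-\nabla\cdot(\tilde v\nabla\phi_F).
\end{equation}
For $r_0/8\le|z|\le4r_0$ we have, with all derivatives,
\begin{equation}\label{shift}
F(p_j+z)=F_j(z)+O(\ell^2Z).
\end{equation}
So $\|F\|_{L^1(d\geq r_0/8)}\lesssim\ell^2P$. In $\{d\geq r_0/4\}$, the field generated by the part of $F$ near the centers is harmonic and of size $O(D+P)$. In \eqref{eqF} it is multiplied by $\nabla\tilde v=O(\ell^2)$. Interior parabolic estimates therefore give $\|F\|_{C^2(d\geq r_0/2)}\lesssim\ell^2R$.

It follows that $\nabla\phi_{v_0-\tilde v_0}=O(\ell^2R)$ in $C^1$. Likewise, in $C^1(|z|\geq r_0)$,
$$|\nabla\phi_{f_k}|\lesssim\Big|\int f_k\Big|+\int|z||f_k|+\ell^2R\lesssim\ell R .$$
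Thus the errors in \eqref{fields} for $v$ and $\tilde v$ differ by $O(\ell R)$. Subtracting \eqref{eqp} and \eqref{bg} for the two solutions, we obtain
\begin{gather}
\dot p-\dot{\tilde p}=\nabla W(p)-\nabla W(\tilde p)+O(\ell R),\label{dp}\\
\|b_j-\tilde b_j\|_{C^1}+\|\nabla\phi_F\|_{L^\infty(d\geq r_0)}\lesssim Z+\ell R,\qquad\|g_j-\tilde g_j\|_\infty\lesssim\ell^2R.\label{db}
\end{gather}
Hence Proposition \ref{prop:diff} applies to $f_j$ at each time $T\le\tau_0$, with both of its constants equal to $CR(T)$.

\subsection{Estimation of $P$}
Write Kato's inequality for $F_j$ in the moving frame, and test it with $\theta\chi$. Write it for \eqref{eqF}, and test it with $\Theta\chi_0$. When we add the results, the terms containing derivatives of the cutoffs cancel up to $O(\ell^2Z)$, by \eqref{shift}.

By \eqref{theta}, \eqref{pot} and \eqref{fields}, the function $(\pd_\tau+\Delta+(\nabla\phi_v+y/2)\cdot\nabla)\Theta$ is at most $C\ell d$ for $d\le r_0$ and at most $CE$ elsewhere. The source terms near the centers are bounded as in the proof of \eqref{dtail}, with $\rho=1$. The outer source is bounded using \eqref{db} and $\|\nabla\tilde v\|_{L^1(d\geq r_0)}\lesssim\ell^2$. Finally $\int g_j=\int v(\Delta\chi+(\nabla\phi_{v_j}+b_j)\cdot\nabla\chi)$. Altogether,
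$$\dot\Omega\le C\ell^2(D+Z+\ell R),\qquad\Big|\frac d{d\tau}\int f_j\Big|\lesssim\Omega+\ell^2(Z+\ell R).$$
Both $\Omega$ and $\int f_j$ vanish at $-\infty$. We integrate, using $\ell(\sigma)^2\le e^{\frac34(\sigma-\tau)}\ell(\tau)^2$, and find
\begin{equation}\label{estP}
P^*\lesssim D^*+Z^*+\ell R .
\end{equation}

\subsection{Estimation of $Z$}
The difference $\xi=p-\tilde p$ is $O(e^{\kappa\tau})$ and satisfies $\Pi\xi(\tau_0)=0$. By \eqref{dp},
$$|\dot\xi-H\xi|\le o(1)|\xi|+C\ell(\tau_0)R_0e^{(\tau-\tau_0)/4}.$$
Estimate \eqref{dich} of the Appendix, with $a=\kappa$, gives
\begin{equation}\label{estZ}
Z(\tau)\lesssim\ell(\tau_0)R_0\qquad\text{for all }\tau\le\tau_0 .
\end{equation}

\subsection{Estimation of $D$}
Let $Y_j=e^{-\tau}\int\Xi_j(z;p)f_j$. By \eqref{expPsi}, \eqref{defJ} and the definition of $P$,
\begin{equation}\label{YIJ}
I_j-\tilde I_j=e^\tau Y_j+O(\ell^2R),\qquad J_j-\tilde J_j=Y_j+O(e^{-\tau}\ell^2R).
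\end{equation}
Apply \eqref{virial} to $v_j$ and to $\tilde v_j$ with the same function $\Xi_j(z;p)$, and subtract. By \eqref{Xi}, the terms in which the operator acts against $f_j$ give $e^\tau Y_j+O(\int(|z|^3+E|z|)|f_j|)$. This error is $O(\ell^2R)$ by \eqref{dtail}. The terms containing $\cB$, $\delta$ or $g$ differ by $O(\ell^2R)$. By \eqref{center} and \eqref{db}, the term with $b_j-\tilde b_j$ is $O(\ell^2L(Z+\ell R))$. Using \eqref{JI} and $J(\tau_0)=\tilde J(\tau_0)$, we get
$$|\dot Y_j|\lesssim|J|\Big(\frac RL+Z\Big),\qquad|Y_j(\tau_0)|\lesssim\frac{|J(\tau_0)|R_0}{L(\tau_0)}.$$
By \eqref{ode2}, $|J(\sigma)|\lesssim e^{(\sigma-\tau)/16}|J(\tau)|$ for $\tau\le\sigma\le\tau_0$. With \eqref{estZ}, integration from $\tau_0$ gives
$$|Y_j(\tau)|\le o(1)R_0|J(\tau)|e^{(\tau_0-\tau)/8}.$$
Now \eqref{YIJ} and \eqref{dlaw} yield $D^*(\tau_0)=o(1)R_0$. Together with \eqref{estP} and \eqref{estZ}, this gives $R_0=o(1)R_0$. So $R_0=0$ and $v=\tilde v$. Proposition \ref{prop:uniq} is proved. \qed

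\section{Construction of the solutions}\label{sec:ex}

\subsection{Bootstrap argument}
Fix $\tau_1<\tau_0$. For the datum \eqref{datum},
$$e^{\tau_1}J_j=8\pi\ell_j^2\log(1/\ell_j^2)+O\Big(\sum_k\ell_k^2\Big),$$
and the remainder obeys the same bound after applying $\ell_k\pd_{\ell_k}$. In the variables $\log\ell_j^2$ and $\log J_j$, this map is $C^1$ close to a translation near $\ell_j^2=e^{\tau_1}J_j/(8\pi|\tau_1|)$. Hence each $x=(\zeta,J)\in\cD_{\tau_1}$ determines a datum \eqref{datum}, continuous in $x$, with $p(\tau_1)=\bar p(\tau_1)+\zeta$ and $\cP_{\tau_1}=x$. Let $u_x$ be the corresponding solution. Let $\tau(x)\le\tau_0$ be the largest time up to which it stays trapped.

\begin{lemma}\label{lem:boot}
Let $\tau_0$ be sufficiently negative, independently of $\tau_1$. On $[\tau_1,\tau(x)]$ we have $\|v\|_\infty\lesssim\ell^{-2}$, and the first two inequalities in \eqref{trap} are strict. If $\cP_\tau(u_x)\in\pd\cD_\tau$, then $\cP_\tau(u_x)$ leaves $\cD_\tau$ transversally at that time.
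\end{lemma}

\begin{proof}
Proposition \ref{prop:ode} applies. It gives $E\simeq\ell^2L\simeq e^\tau|J|$, so $E\ll e^{4\tau/5}$ and $L\sim|\tau|$. Since $J\in\mathcal C$, \eqref{law} gives $\mu_j\simeq\ell^2$. Then Proposition \ref{prop:profile} gives $\|v\|_\infty\lesssim\ell^{-2}$. In particular the solution does not blow up while it is trapped.

The difference $\xi=p-\bar p$ satisfies $\dot\xi=H\xi+o(e^{\kappa\tau})$ and $(1-\Pi)\xi(\tau_1)=0$. Since $H\le0$ on the range of $1-\Pi$, we get $(1-\Pi)\xi=o(e^{\kappa\tau})$. It remains to check the three kinds of faces of $\cD_\tau$.
\begin{itemize}
\item If $|\Pi\xi|=e^{\kappa\tau}$, then $\frac d{d\tau}\log|\Pi\xi|\geq4\kappa-o(1)>\kappa$.
\item By \eqref{ode2}, $\frac d{d\tau}\log(\omega^*\cdot J)=-(\beta+o(1))/|\tau|$. Since $K>|\beta|$, the function $|\tau|^{-K}\omega^*\cdot J$ has positive derivative, and $|\tau|^K\omega^*\cdot J$ has negative derivative.
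\item Suppose that $J_j/\omega_j=2J_k/\omega_k$. Then these are the largest and the smallest of the ratios $J_l/\omega_l$. We have
$$(AJ)_j-\beta J_j=\sum_{l\neq j}A_{jl}\omega_l\Big(\frac{J_l}{\omega_l}-\frac{J_j}{\omega_j}\Big)\le-c|J|,$$
and likewise $(AJ)_k-\beta J_k\geq c|J|$. By \eqref{ode2}, $J_j/J_k$ has positive derivative.\qedhere
\end{itemize}
\end{proof}

\subsection{End of the proof of Theorem \ref{th:class}}
By Lemma \ref{lem:boot} and continuous dependence on the data, $\tau(x)$ is continuous. It equals $\tau_1$ on $\pd\cD_{\tau_1}$. If $\tau(x)<\tau_0$, then $\cP_{\tau(x)}(u_x)\in\pd\cD_{\tau(x)}$. The coordinates
$$\Big(e^{-\kappa\tau}\zeta,\ \frac J{\omega^*\cdot J},\ \frac{\log(\omega^*\cdot J)}{\log|\tau|}\Big)$$
identify every $\cD_\tau$ with one fixed convex body. In these coordinates, $x\mapsto\cP_{\tau(x)}(u_x)$ is a continuous map of this body to itself, equal to the identity on the boundary. By Brouwer's theorem it is onto. Hence each interior point of $\cD_{\tau_0}$ is reached at time $\tau_0$ by a solution that is trapped on $[\tau_1,\tau_0]$.

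Consider now any sequence of solutions trapped on $[\tau_1,\tau_0]$, either as above with $\tau_1\to-\infty$, or ancient. On compact time intervals they are uniformly bounded, because $\|v\|_\infty\lesssim\ell^{-2}\lesssim e^{-\tau}|\tau|^{K+1}$. They are also tight. Indeed, by \eqref{sym}, for every fixed $\sigma<\tau$ the mass of $v(\tau)$ outside a large ball $B_r$ is at most $e^{4\sigma/5}+C_\sigma r^{-2}$. By parabolic estimates, a subsequence converges in $C_{loc}((-\infty,\tau_0];L^1)$ to an ancient solution. The conditions \eqref{trap} and the value of $\cP_{\tau_0}$ pass to the limit.

Thus $\cA_{\tau_0}$ is compact, and its image contains the interior of $\cD_{\tau_0}$. So the image is all of $\cD_{\tau_0}$. By Proposition \ref{prop:uniq}, $\cP_{\tau_0}$ is a continuous bijection between compact spaces, hence a homeomorphism. \qed

\section{Proof of Corollary \ref{cor:two}}\label{sec:cor}

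For $N=2$ the solutions of \eqref{points} are $x_0\pm2\sqrt{t_0-t}\,\mathbf e$ with $|\mathbf e|=1$. The class $\cA(\bar q)$ does not depend on $x_0$ or $t_0$. By Theorem \ref{th:main}, every ancient solution of mass $16\pi$ is therefore a rotation of an element of the class $\cA$ given by $\bar p=p^*=((2,0),(-2,0))$. The eigenvalues of $H$ are $\frac12,\frac12,1,0$. So each $\cA_\tau$ is a closed ball of dimension $5$.

The four-dimensional group of maps $u\mapsto a^2u(a(x-x_0),a^2(t-t_0))$ acts on $\cA$. The action is free. Indeed, if an element fixes $u$, then $a=1$, because the constant $c$ of Theorem \ref{th:main} is multiplied by $a^{-2}$. Next $t_0=0$, because the distance between the bubbles tends to infinity. Finally $x_0=0$, because $u$ is integrable.

In the variables $(y,\tau)$, an element of the group acts by a bounded time shift, a dilation by $1+O(e^\tau)$ and a translation by $O(e^{\tau/2})$. So, by \eqref{JI}, the estimates \eqref{strict} hold uniformly on $\Gamma u$ for any compact subset $\Gamma$ of the group. Hence $\Gamma u$ is a homeomorphic copy of $\Gamma$ inside some $\cA_{\tau'}$. If there were only countably many orbits, Baire's theorem would give a set $\Gamma u$ containing a ball of dimension $5$. This contradicts invariance of domain. Only the rotations by $0$ and $\pi$ map elements of $\cA$ into $\cA$, so the second assertion follows.

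The map $x\mapsto-x$, together with the exchange of the two labels, preserves $\cA_\tau$ and acts linearly on $\cD_\tau$. By uniqueness, the even elements of $\cA_\tau$ correspond exactly to its fixed points. These are the points where $J_1=J_2$ and $\zeta$ is a multiple of $p^*$. So the even elements form a closed disc $\cA_\tau^{ev}$. The two-dimensional subgroup $\{x_0=0\}$ acts freely on the even solutions. By invariance of domain, applied in a larger disc $\cA^{ev}_{\tau'}$, each of its orbits meets $\cA_\tau^{ev}$ in a relatively open set. The discs are connected and nested, so there is exactly one orbit. \qed

\section{Appendix}

The first lemma is a form of the $\eps$-regularity theorem; see \cite{SS,CLW,BC}.

\begin{lemma}\label{lem:reg}
Let $u\geq0$ have mass at most $M$ and solve $\pd_tu=\Delta u-\nabla\cdot(u(\nabla\phi_u+b))$ in $P_r=B_r\times(-r^2,0]$, with $|\nabla^ib|\lesssim r^{-1-i}$ for each $i$. There is $\eps_0>0$ such that, if $\sup_t\int_{B_r}u\le\eps_0$, then
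$$|\nabla^iu|\lesssim r^{-4-i}\iint_{P_r}u\qquad\text{in }P_{r/2}.$$
For $r\simeq1$ the same holds in a cylinder cut by an initial time, if the datum is small in $C^{i+1}(B_r)$ and its norm is added to the right side.
\end{lemma}

\begin{proof}
Take $r=1$. Let $\varrho$ be the parabolic distance to the parabolic boundary of $P_{9/10}$. Suppose that the maximum of $\varrho^2u$ exceeds $4$. Rescale around the maximum point so that $u=1$ there. Then $u\le4$ in the unit backward cylinder, so the drift is bounded in terms of $M$ in a smaller cylinder. The local $L^1$--$L^\infty$ estimate for linear equations gives $1\lesssim\eps_0$, which is false for small $\eps_0$. So $u$ is bounded in $P_{4/5}$. Since $\nabla\phi_u$ is one derivative smoother than $u$, iterating linear estimates gives the result. The same argument works up to an initial time.
\end{proof}

\begin{lemma}\label{lem:renewal}
Let $n\to\infty$ along integers. Let $a_n:[0,n]\to\RR$ be uniformly bounded, with $a_n(n-\sigma)-a_n(n)\to0$ locally uniformly in $\sigma\geq0$. Assume that there are numbers $V_n$ with
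$$\Big|\int_0^s\frac{a_n(s-\sigma)}{1+\sigma}d\sigma-V_n\Big|\lesssim1+\log\frac{n+1}{s+1}\qquad\text{for }0\le s\le n .$$
Then $a_n(n)-V_n/\log n\to0$.
\end{lemma}

\begin{proof}
Put $\alpha_i=\int_{i-1}^ia_n$ for $1\le i\le n$, $\alpha_i=0$ for $i\le0$, and $F_i=\sum_{k\geq0}\alpha_{i-k}/(k+1)$. Then $|F_i-V_n|\lesssim1+\log(n/i)$ and $|V_n|\lesssim\log n$. We have
$$\Big(\sum_{k\geq0}\frac{x^k}{k+1}\Big)^{-1}=\int_0^1(1-x)^tdt=1-\sum_{k\geq1}c_kx^k,\qquad c_k=\int_0^1\frac tk\prod_{1\le i<k}\Big(1-\frac ti\Big)dt .$$
The $c_k$ are positive and $\sum c_k=1$. The product behaves like $k^{-t}/\Gamma(1-t)$, so $c_k\sim1/(k\log^2k)$. Inverting the convolution,
$$\alpha_n=F_n\sum_{k\geq n}c_k+\sum_{k<n}c_k(F_n-F_{n-k}).$$
The first term is $V_n/\log n+o(1)$. Since $F_i-F_{i-1}=\sum_{k\geq1}\frac{\alpha_i-\alpha_{i-k}}{k(k+1)}$, each fixed term of the last sum tends to $0$. The terms with $k_0<k\le n/2$ contribute $O(\sum_{k>k_0}c_k)$. Those with $k>n/2$ contribute $O(\log^{-2}n)$. Finally $\alpha_n-a_n(n)\to0$.
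\end{proof}

The last lemma collects standard facts on perturbed gradient flows. We use the notation $H$, $\Pi$, $\kappa$ of Section \ref{sec:trap}, and set $\|\xi\|_a=\sup_{\tau\le\tau_0}e^{a(\tau_0-\tau)}|\xi(\tau)|$ for $0<a\le2\kappa$. If $\dot\xi=H\xi+f$ and $\|\xi\|_a+\|f\|_a<\infty$, then
\begin{equation}\label{duhamel}
\xi(\tau)=e^{(\tau-\tau_0)H}\Pi\xi(\tau_0)-\int_\tau^{\tau_0}e^{(\tau-\sigma)H}\Pi f\,d\sigma+\int_{-\infty}^\tau e^{(\tau-\sigma)H}(1-\Pi)f\,d\sigma .
\end{equation}
Consequently
\begin{equation}\label{dich}
\|\xi\|_a\le C_a\big(|\Pi\xi(\tau_0)|+\|f\|_a\big).
\end{equation}

\begin{lemma}\label{lem:ode}
Let $p(\tau)$ stay in a compact set of configurations and satisfy $\dot p=\nabla W(p)+O(e^{\tau/2})$ as $\tau\to-\infty$. Then $p=p^*+O(|\tau|^{-\gamma})$ for some critical point $p^*$ and some $\gamma>0$. There is a solution of $\dot{\bar p}=\nabla W(\bar p)$ with $p-\bar p=O(e^{2\kappa\tau})$. Every solution $\bar p$ with $p-\bar p$ exponentially small satisfies this bound.
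\end{lemma}

\begin{proof}
For large $C$, the function $\mathcal W=W(p)+Ce^\tau-W_*$ satisfies $\dot{\mathcal W}\geq\frac12|\nabla W(p)|^2+e^\tau$. We choose the constant $W_*$ so that $\mathcal W\to0$ at $-\infty$. Then $W=W_*$ on the compact set of limit points of $p$. Since $W$ is analytic, the \L ojasiewicz inequality \cite{Lo} gives $|W-W_*|^{1-\alpha}\lesssim|\nabla W|$ near this set, for some $\alpha\in(0,\frac12)$. Thus $\mathcal W^{2-2\alpha}\lesssim\dot{\mathcal W}$, so $\mathcal W$ decays like a power of $|\tau|$. Moreover $|\dot p|\lesssim\dot{\mathcal W}^{1/2}\lesssim\frac d{d\tau}\mathcal W^\alpha$. This proves the first assertion.

The function $\bar p=p-\xi$ is an exact solution if and only if $\dot\xi=H\xi+f$, with
$$f=\big(\nabla W(p)-\nabla W(p-\xi)-H\xi\big)+\big(\dot p-\nabla W(p)\big).$$
The first bracket has a small Lipschitz constant in $\xi$ when $\xi$ is small and $\tau_0$ is very negative. So, for small $\Pi\xi(\tau_0)$, \eqref{duhamel} defines a contraction in a small ball of $\|\cdot\|_{2\kappa}$. This gives $\bar p$. It is also a contraction in a small ball of $\|\cdot\|_a$ for any fixed $a\le2\kappa$, and the two fixed points coincide. This gives the last assertion.
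\end{proof}

\end{document}
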